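\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{atheo}{Theorem}[section]
\numberwithin{equation}{section}

\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\R{\mathbf R}\def\C{\mathbf C}
\def\F{\mathbf F}\def\Qbar{\overline{\mathbf Q}}\def\AF{\mathbb A_f}
\def\oo{\mathfrak o}
\def\abs#1{\lvert#1\rvert}\def\norm#1{\lVert#1\rVert}
\def\dd{\,\mathrm d}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

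\title[Bounded Faltings height in an isogeny class]
{Abelian varieties of bounded Faltings height in an isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over $\Qbar$, with endomorphism ring $\Z$, which satisfies the Mumford--Tate conjecture. We prove an asymptotic formula, with an error term, for the number of abelian varieties isogenous to $A$ whose Faltings height is at most $T$. The exponents are determined by a compactification of $\PGL_{2g}$ attached to the Hodge structure of $A$. For $g\geq2$ outside an explicit set of density zero, the result is unconditional and this number is asymptotic to $c\,Te^{4gT}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finiteness theorem for objects of bounded height raises the problem of counting them. For projective spaces, this was done by Schanuel~\cite{schanuel}. For more general varieties, Batyrev and Manin~\cite{bm} predict an answer in terms of two geometric invariants.

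We consider this problem for the stable Faltings height $h$ on an isogeny class. Given an abelian variety $A$ over $\Qbar$, let $N(T)$ be the number of isomorphism classes of abelian varieties $A'$ over $\Qbar$ which are isogenous to $A$ and satisfy $h(A')\leq T$. The field of definition of $A'$ is not restricted, so that even the finiteness of $N(T)$ does not follow from the theorem of Faltings~\cite{faltings}.

For elliptic curves, the variation of $h$ under isogeny is well understood: see Nakkajima and Taguchi~\cite{nt} in the case of complex multiplication, and Szpiro and Ullmo~\cite{su} in the other case. Autissier computed the mean height of the quotients by cyclic subgroups of given order, first for elliptic curves~\cite{aut1} and then in any dimension~\cite{aut2}. The finiteness of $N(T)$ was proved by Mocz~\cite{mocz} for abelian varieties with complex multiplication, and by Kisin and Mocz~\cite{km} under the Mumford--Tate conjecture. In another direction, Hortsch~\cite{hortsch} counted elliptic curves over $\Q$ by their Faltings height. To our knowledge, the growth of $N(T)$ has not been determined in dimension $g\geq2$.

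Our approach to this question has two steps:
\begin{enumerate}
\item[a)] we compare the Faltings height, prime by prime, with an algebraic height on the adelic points of $\PGL_{2g}$;
\item[b)] we compute the adelic volumes defined by this algebraic height, and show that the local discrepancies leave the exponents unchanged.
\end{enumerate}
The precise statements are as follows.

\subsection{Variation of the height under isogeny}

We view $\Qbar$ as a subfield of $\C$. Let $g\geq1$ be the dimension of $A$, and put $n=2g$, $\Lambda=\mathrm H_1(A(\C),\Z)$ and $V=\Lambda\otimes\Q$. Fix a basis of $\Lambda$. It identifies $\GL(V)$ with $\GL_n$, and it defines sup-norms on $V\otimes\C_p$ and on its exterior powers. The absolute value of $\C_p$ is normalized by $\abs p=1/p$.

Let $\AF$ be the ring of finite adeles of $\Q$. For $x\in\GL_n(\AF)$, let $\Lambda_x\subset V$ be the lattice with completions $x_p^{-1}(\Lambda\otimes\Z_p)$, and let $A_x$ be the abelian variety isogenous to $A$ with $A_x(\C)=V_\R/\Lambda_x$. Every member of the isogeny class is obtained in this way. Up to isomorphism, $A_x$ depends only on the class of $x$ in $\PGL_n(\widehat\Z)\backslash\PGL_n(\AF)$.

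Let $\mu$ be the cocharacter of $\GL(V_\C)$ with weight $1$ on $V^{-1,0}\simeq\Lie A_\C$ and weight $0$ on $V^{0,-1}$. The Mumford--Tate group $M$ is the smallest algebraic subgroup of $\GL_n$, defined over $\Q$, through which $\mu$ factors. It is connected and reductive. The \emph{Mumford--Tate conjecture} for $A$ asserts that, for every prime $p$, the group $M_{\Q_p}$ is the identity component of the Zariski closure of the image of Galois acting on the Tate module of a model of $A$.

Let $E$ be the field of definition of the $M(\C)$-conjugacy class of $\mu$, and put $\nu=[E:\Q]$. The orbit of $V^{-1,0}$ in the Grassmannian of $g$-planes is a flag variety $\mathscr F$ of $M$, defined over $E$. Let $R\subset\bigwedge^gV_E$ be its linear span in the Pl\"ucker embedding. We write $\mathscr F_\sigma$ and $R_\sigma$ for their base changes by an embedding $\sigma$ of $E$. For $x\in\GL_n(\Q_p)$, we define, using operator norms,
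\begin{equation}\label{eq.H}
 H_p(x)=\abs{\det x}^{-1/2}\prod_{\sigma\colon E\to\C_p}
   \norm{(\wedge^gx)|_{R_\sigma}}^{1/\nu}.
\end{equation}
This is a function on $\PGL_n(\Z_p)\backslash\PGL_n(\Q_p)$, and $H_p(1)=1$.

\begin{theo}\label{theo.height}
Assume that $A$ satisfies the Mumford--Tate conjecture. There exist a constant $C$ and real functions $\delta_p$ on $\PGL_n(\Z_p)\backslash\PGL_n(\Q_p)$ such that
\[ h(A_x)=h(A)+\sum_p\delta_p(x_p)\qquad\text{for all $x\in\PGL_n(\AF)$,} \]
and such that, for every prime $p$,
\begin{equation}\label{eq.delta}
 \delta_p(1)=0,\qquad \sup\abs{\delta_p-\log H_p}\leq C\,\frac{\log p}p.
\end{equation}
\end{theo}

In particular, if $\Lambda_x$ contains $\Lambda$ with index $d$, then
\[ h(A_x)=h(A)+\sum_p\log H_p(x_p)+\mathrm O(\log\log 3d). \]
For an elliptic curve without complex multiplication, this is the estimate of Szpiro and Ullmo.

\subsection{Asymptotics in an isogeny class}

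Let $G\neq\{1\}$ be a connected semisimple subgroup of $\PGL_n$, defined over $\Q$. Let $N_G(T)$ be the number of isomorphism classes of varieties $A_x$, with $x\in G(\AF)$, of height at most $T$. For $G=\PGL_n$, this is $N(T)$.

\begin{theo}\label{theo.count}
Assume that $\End(A)=\Z$ and that $A$ satisfies the Mumford--Tate conjecture. There exist a rational number $a>0$, an integer $b\geq1$, a polynomial $P$ of degree $b-1$ with positive leading coefficient, and a real number $\varepsilon>0$ such that, when $T\to\infty$,
\[ N_G(T)=P(T)\,e^{aT}+\mathrm O\bigl(e^{aT-\varepsilon\sqrt T}\bigr). \]
The numbers $a$ and $b$ depend only on $G$ and $\mathscr F$.
\end{theo}

The exponents have the following description. We show that the $H_p$ are the local heights of a $\Q$-divisor $\sum\lambda_\alpha D_\alpha$ on a smooth compactification of $G$, where the $D_\alpha$ are the components of the boundary and \emph{all} the $\lambda_\alpha$ are positive. Let $d_\alpha$ be the order of the pole along $D_\alpha$ of an invariant volume form. Then $a=\max d_\alpha/\lambda_\alpha$, and $b$ is the number of components at which the maximum is attained. The leading coefficient of $P$ is the Euler product~\eqref{eq.constant}. We also obtain a limit law for the local components of the isogenies (Corollary~\ref{coro.local}).

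\subsection{The symplectic case}

Suppose that $\End(A)=\Z$, and that $2g$ is neither a $k$th power nor a binomial coefficient $\binom{2k}k$ with $k>1$ odd. This excludes only $g=4,10,16,32,64,108,\dots$ By a theorem of Pink~\cite[Theorem~5.14]{pink}, which extends results of Serre, the Mumford--Tate conjecture then holds and $M=\GSp_{2g}$. The next theorem is therefore unconditional for these varieties.

\begin{theo}\label{theo.generic}
Assume that $M=\GSp_{2g}$ and that $A$ satisfies the Mumford--Tate conjecture.
\begin{enumerate}
\item[a)] If $A\to A'$ is an isogeny whose kernel has elementary divisors $e_1\mid e_2\mid\dots\mid e_{2g}$, then
\[ h(A')=h(A)+\frac12\log\frac{e_{g+1}\cdots e_{2g}}{e_1\cdots e_g}
 +\mathrm O(\log\log 3e_{2g}). \]
\item[b)] There is $c>0$ such that $N(T)\sim c\,e^{4T}$ if $g=1$, and $N(T)\sim c\,Te^{4gT}$ if $g\geq2$.
\item[c)] If $g\geq2$ and $A$ is principally polarized, the number of principally polarized abelian varieties isogenous to $A$ of height at most $T$ is asymptotic to $c'e^{(2g+1)T}$, for some $c'>0$.
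\end{enumerate}
\end{theo}

We do not remove the Mumford--Tate hypothesis in the remaining dimensions, and we obtain no asymptotic formula when $\End(A)\neq\Z$.

\subsection*{Roadmap of the paper}

Theorem~\ref{theo.height} is proved in Section~\ref{sec.local}. The use of $p$-adic Hodge theory to study the variation of the height is due to Faltings~\cite{faltings} and was developed in~\cite{mocz,km}, while the averaging over Galois conjugates goes back to~\cite{su}. What we need is a two-sided estimate which is uniform in the isogeny and improves as $p$ grows.

In Section~\ref{sec.geometry}, we prove a stability property of $\mathscr F$ and construct the compactification. Section~\ref{sec.zeta} contains the proof of Theorem~\ref{theo.count}. It uses the computation of local height integrals by Denef~\cite{denef} and by Chambert-Loir and Tschinkel~\cite{clt}, and the comparison of their product with Dedekind zeta functions made in~\cite{clt}. In Section~\ref{sec.examples}, we compute the exponents in the symplectic case. The Tauberian argument is given in the Appendix.

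\section{Isogenies and local heights}\label{sec.local}

Implied constants may depend on $A$ and on the chosen basis of $\Lambda$, and later on $G$, but they do not depend on $p$. We write $\oo$ for the ring of integers of $\C_p$, and we fix a generator of $\Z_p(1)$ in $\C_p$. Haar measures on compact groups have mass $1$.

\subsection{The isogeny formula}

\subsubsection{Semiabelian models}
Let $\Sigma_p$ be the set of embeddings $\iota\colon\Qbar\to\C_p$. It is a principal homogeneous space under $\Gal(\Qbar/\Q)$, hence carries an invariant probability measure. For $\iota\in\Sigma_p$, the base change $A_\iota$ has a semiabelian model $\mathscr A_\iota$ over $\oo$, obtained from a number field over which $A$ is semistable. An isogeny $\varphi\colon A\to A'$ extends to these models and induces an injective map $\Lie\varphi_\iota$ between free $\oo$-modules of rank $g$. With this notation, the formula of Faltings~\cite[Lemma~5]{faltings} reads
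\[ h(A')-h(A)=\frac12\log\deg\varphi
 +\sum_p\int_{\Sigma_p}\log\abs{\det\Lie\varphi_\iota}\dd\iota. \]

\subsubsection{The local terms}
If $x\in\GL_n(\AF)$ has entries in $\widehat\Z$, the inclusion $\Lambda\subset\Lambda_x$ defines an isogeny $\varphi\colon A\to A_x$ of degree $\prod_p\abs{\det x_p}^{-1}$. We put
\[ \delta_p(x_p)=-\frac12\log\abs{\det x_p}
 +\int_{\Sigma_p}\log\abs{\det\Lie\varphi_\iota}\dd\iota. \]
An isogeny of degree prime to $p$ induces an isomorphism on the Lie algebras over $\oo$. Hence this number depends only on the coset $\GL_n(\Z_p)x_p$. When $\varphi$ is replaced by $p\varphi$, the two terms change by $g\log p$ and $-g\log p$. We thus obtain a function $\delta_p$ on $\PGL_n(\Z_p)\backslash\PGL_n(\Q_p)$. By construction, $\delta_p(1)=0$ and $h(A_x)=h(A)+\sum_p\delta_p(x_p)$.

\subsection{Hodge--Tate subspaces}

\subsubsection{Integral structures}
The embedding $\iota$ identifies the Tate module of $A_\iota$ with $\Lambda\otimes\Z_p$. Let
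\[ W_\iota\subset V\otimes\C_p \]
be the summand $\Lie(A_\iota)(1)$ of the Hodge--Tate decomposition, and let $w_\iota$ be a vector of norm $1$ on the line $\bigwedge^gW_\iota$.

Let $\mathscr G$ be the connected $p$-divisible group attached to the formal group of $\mathscr A_\iota$. One has $\Lie\mathscr G=\Lie\mathscr A_\iota$, and $T_p\mathscr G$ is a saturated submodule of $\Lambda\otimes\Z_p$. We use the following theorem of Fargues~\cite{fargues1,fargues2}: for any $p$-divisible group $\mathscr G$ over $\oo$, the cokernel of the Hodge--Tate map
\[ T_p(\mathscr G^\vee)\otimes\oo\longrightarrow\omega_{\mathscr G} \]
is killed by $p^{1/(p-1)}$ if $p$ is odd, and by $4$ if $p=2$. The transposed map is a functorial injection of $\Lie\mathscr G$ into $T_p\mathscr G\otimes\oo$. Its image $\mathfrak l_\iota$ spans $W_\iota$, and the theorem gives, for every $p$,
\begin{equation}\label{eq.fargues}
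 p^{2/(p-1)}\bigl(W_\iota\cap(\Lambda\otimes\oo)\bigr)
 \subset\mathfrak l_\iota\subset W_\iota\cap(\Lambda\otimes\oo).
\end{equation}

\begin{lemm}\label{lemm.HT}
For every $p$ and every $x\in\GL_n(\Q_p)$, one has
\[ \left|\delta_p(x)-\int_{\Sigma_p}
 \log\frac{\norm{(\wedge^gx)w_\iota}}{\abs{\det x}^{1/2}}\dd\iota\right|
 \leq\frac{2g\log p}{p-1}. \]
\end{lemm}

\begin{proof}
We may assume that $x$ has entries in $\Z_p$, and we view it as an adele with trivial components away from $p$. The isogeny $\varphi\colon A\to A_x$ identifies the rational Tate modules and their Hodge--Tate subspaces. It identifies $\Lie\varphi_\iota$ with an inclusion $\mathfrak l_\iota\subset\mathfrak l'_\iota$ of lattices in $W_\iota$.

The determinant of the inclusion
\[ W_\iota\cap(\Lambda\otimes\oo)\subset W_\iota\cap(\Lambda_x\otimes\oo) \]
has absolute value equal to the norm of $w_\iota$ relative to $\Lambda_x$, that is, to $\norm{(\wedge^gx)w_\iota}$. By~\eqref{eq.fargues}, applied to $A$ and to $A_x$, the inclusions of $\mathfrak l_\iota$ and $\mathfrak l'_\iota$ in these two lattices have determinants of absolute value between $p^{-2g/(p-1)}$ and $1$. Therefore $\log\abs{\det\Lie\varphi_\iota}$ and $\log\norm{(\wedge^gx)w_\iota}$ differ by at most $2g\log p/(p-1)$. It remains to integrate over $\iota$.
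\end{proof}

The next lemma is a known consequence of Blasius's theorem that, on an abelian variety over $\Qbar$, the $p$-adic comparison isomorphism matches the \'etale and de Rham components of every Hodge class (\cite{blasius}; see also~\cite[\S5.6]{moonen}).

\begin{lemm}\label{lemm.blasius}
Let $\iota\in\Sigma_p$ and $\sigma=\iota|_E$. Then $W_\iota\in\mathscr F_\sigma(\C_p)$.
\end{lemm}

\begin{proof}
The group $M$ is the stabilizer of finitely many Hodge classes in the spaces $\End(V)^{\otimes j}$. Their de Rham components are defined over $\Qbar$, by~\cite{deligne}. They induce tensors on the graded $\Qbar$-vector space $D$ associated with the Hodge filtration of the de Rham homology of $A$.

The Hodge decomposition gives an isomorphism $D_\C\simeq V_\C$ which preserves the tensors and sends $\Lie A_\C$ to $V^{-1,0}$. Hence there is also a tensor-preserving isomorphism $D\simeq V_{\Qbar}$. The two isomorphisms differ by an element of $M(\C)$, so the second one sends $\Lie A$ to a point of $\mathscr F(\Qbar)$.

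By the theorem of Blasius, the Hodge--Tate isomorphism $D\otimes_\iota\C_p\simeq V\otimes\C_p$ preserves the tensors. It thus differs from the base change of the previous isomorphism by an element of $M(\C_p)$. Since it sends $\Lie A_\iota$ to $W_\iota$, the lemma follows.
\end{proof}

\subsubsection{The Galois action}\label{sss.galois}
Choose a model of $A$ over a number field $K\supset E$, and let $\rho_p$ be the representation of $\Gal(\Qbar/K)$ on $\Lambda\otimes\Z_p$. For $\gamma\in\Gal(\Qbar/K)$, the varieties $A_{\iota\gamma}$ and $A_\iota$ coincide, and the two identifications of their Tate module differ by $\rho_p(\gamma)$. Hence
\begin{equation}\label{eq.equivariance}
 W_{\iota\gamma}=\rho_p(\gamma)^{-1}W_\iota.
\end{equation}
By~\cite{deligne}, we may choose $K$ such that, for all $p$, the image $\Gamma_p$ of $\rho_p$ is contained in $M(\Z_p)=M(\Q_p)\cap\GL_n(\Z_p)$. If $A$ satisfies the Mumford--Tate conjecture, a theorem of Cadoret and Moonen~\cite[Theorem~A]{cm} states that
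\begin{equation}\label{eq.index}
 \sup_p\,[M(\Z_p):\Gamma_p]<\infty.
\end{equation}

\subsection{Logarithmic averages}

\begin{lemm}\label{lemm.polynomial}
Let $Q\in\C_p[t_1,\dots,t_r]$ be a nonzero polynomial of degree at most $m$, and let $\norm Q$ be the largest absolute value of its coefficients. Then
\[ \int_{\Z_p^r}\log\abs{Q(t)}\dd t\geq\log\norm Q-\frac{rm\log p}{p-1}. \]
\end{lemm}

\begin{proof}
Let first $r=1$. Since the norm is multiplicative, we may assume that $Q=t-z$. If $\abs z>1$, then $\abs Q=\norm Q$ on $\Z_p$. Otherwise, for $j\geq0$, the set of $t\in\Z_p$ with $\abs{t-z}<p^{-j}$ is contained in a coset of $p^{j+1}\Z_p$. The integral of $-\log\abs{t-z}$ is then at most $\sum_{j\geq0}p^{-j-1}\log p$, as required.

In general, write $Q=\sum Q_j\,t_r^j$ and choose $j$ with $\norm{Q_j}=\norm Q$. By the first case, the integral with respect to $t_r$ is at least
\[ \log\abs{Q_j(t_1,\dots,t_{r-1})}-m\log p/(p-1). \]
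We conclude by induction on $r$.
\end{proof}

\begin{prop}\label{prop.average}
Let $\iota\in\Sigma_p$, let $\sigma=\iota|_E$, and let $\ell$ be a linear form of norm $1$ on $R_\sigma$. Then, uniformly in $p$, $\iota$ and $\ell$,
\[ 0\leq-\int_{M(\Z_p)}\log\abs{\ell(\gamma w_\iota)}\dd\gamma\ll\frac{\log p}p. \]
\end{prop}

\begin{proof}
By Lemma~\ref{lemm.blasius}, $f(\gamma)=\ell(\gamma w_\iota)$ is a regular function on $M_{\C_p}$, and $\abs f\leq1$ on $M(\Z_p)$. This gives the first inequality.

The group $M$ is unirational over $\Q$ \cite[Theorem~18.2]{borel}. We may thus fix a polynomial $\Delta\in\Z[t_1,\dots,t_r]$ and a dominant morphism $\theta\colon\{\Delta\neq0\}\to M$ such that $\Delta(0)\neq0$, $\theta(0)=1$, and the matrix $\Delta\theta$ has entries in $\Z[t_1,\dots,t_r]$. For $\gamma\in M(\Z_p)$, put
\[ Q_\gamma(t)=\Delta(t)^g f(\theta(t)\gamma). \]
This is a polynomial with coefficients in $\oo$, whose degree is at most a constant $m$.

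If $p$ is large, the data $M$, $\theta$, $\mathscr F_\sigma$ and $R_\sigma$ have good reduction, in the following sense: the reduction of $M$ is smooth and connected; $\theta$ extends over $\Z_p$ on $\{\Delta\neq0\}$ and its reduction is dominant; the reduction of $\mathscr F_\sigma$ is a single orbit and spans the reduction of $R_\sigma$. The reduction of $f$ is then nonzero, so that $\norm{Q_\gamma}=1$ for every $\gamma$. Moreover, the set $\Omega$ of $t\in\Z_p^r$ with $\abs{\Delta(t)}=1$ has measure at least $1/2$, and $\theta(\Omega)\subset M(\Z_p)$. The invariance of the Haar measure and Lemma~\ref{lemm.polynomial} give
\[ -\int_{M(\Z_p)}\log\abs f
 \leq-2\int_{M(\Z_p)}\int_\Omega\log\abs{Q_\gamma(t)}\dd t\dd\gamma
 \leq\frac{2rm\log p}{p-1}. \]

For each of the finitely many other primes, we only need a bound independent of $\iota$ and $\ell$. By~\eqref{eq.equivariance}, we may fix $\iota$. Choose $j$ such that $\theta$ maps $p^j\Z_p^r$ into $M(\Z_p)$. Let $\mathscr E$ be the finite-dimensional $\C_p$-vector space spanned by the matrix coefficients of $M$ on $\bigwedge^gV$. The map $\ell\mapsto f$ is an injection of $R_\sigma^*$ into $\mathscr E$, because the orbit of $w_\iota$ spans $R_\sigma$. Right translations by the compact group $M(\Z_p)$ form a bounded group of automorphisms of $\mathscr E$. Finally, composition with $\theta(p^jt)$ is injective on $\mathscr E$. It follows that the norms of the polynomials $Q_\gamma(p^jt)$ have a positive lower bound, independent of $\gamma$ and $\ell$. Since
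\[ \abs{f(\theta(p^jt)\gamma)}\geq\abs{Q_\gamma(p^jt)}\qquad\text{for $t\in\Z_p^r$,} \]
the same averaging argument gives the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.height}]
Only the inequality in~\eqref{eq.delta} remains to be proved. Let $x\in\GL_n(\Q_p)$, $\iota\in\Sigma_p$ and $\sigma=\iota|_E$. One coordinate of the linear map $(\wedge^gx)|_{R_\sigma}$ has the same norm as the map itself. Rescaling this coordinate, we get a linear form $\ell$ of norm $1$ such that
\[ \abs{\ell(\gamma w_\iota)}\leq
 \frac{\norm{(\wedge^gx)\gamma w_\iota}}{\norm{(\wedge^gx)|_{R_\sigma}}}\leq1
 \qquad\text{for $\gamma\in M(\Z_p)$.} \]
By~\eqref{eq.index} and Proposition~\ref{prop.average},
\[ \int_{\Gamma_p}\log\norm{(\wedge^gx)\gamma w_\iota}\dd\gamma
 =\log\norm{(\wedge^gx)|_{R_\sigma}}+\mathrm O\Bigl(\frac{\log p}p\Bigr). \]
By~\eqref{eq.equivariance}, the left-hand side is the mean of $\log\norm{(\wedge^gx)w_{\iota'}}$ over the embeddings $\iota'$ which agree with $\iota$ on $K$. We now average over $\iota$. Each embedding of $E$ occurs with probability $1/\nu$, and Lemma~\ref{lemm.HT} concludes the proof.
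\end{proof}

\section{Geometry of the local heights}\label{sec.geometry}

In this section, we assume that $\End(A)=\Z$. The commutant of the reductive group $M$ is then $\Q$, so that $M(\C)$ acts irreducibly on $V_\C$.

\subsection{Stability}

The following lemma is proved by the moment map argument of Kempf and Ness~\cite{kn}. The strict inequality requires all the conjugates of $\mathscr F$.

\begin{lemm}\label{lemm.stable}
Let $S$ be a subspace of $V_\C$, distinct from $0$ and $V_\C$. Then
\[ \sum_{\sigma\colon E\to\C}\ \min_{W\in\mathscr F_\sigma(\C)}\dim(S\cap W)
 <\frac\nu2\dim S. \]
\end{lemm}

\begin{proof}
Let $U$ be a maximal compact subgroup of $M(\C)$, and endow $V_\C$ with a $U$-invariant hermitian form. For each $\sigma$, choose a cocharacter $\mu_\sigma$ in the $\sigma$-conjugate of the class of $\mu$ which maps the unit circle into $U$. Its weight spaces are orthogonal. Let $W_\sigma\in\mathscr F_\sigma(\C)$ be the space of weight $1$, and let $\pi_\sigma$ be the orthogonal projection onto it. Since $U$ is Zariski dense in $M_\C$, Schur's lemma gives
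\[ \int_Uu\pi_\sigma u^{-1}\dd u=\tfrac12\,\mathrm{id}. \]

Let $\pi_S$ and $\pi_W$ be the orthogonal projections onto $S$ and onto another subspace $W$. The operator $\pi_S\pi_W\pi_S$ is nonnegative and is the identity on $S\cap W$. Hence $\tr(\pi_S\pi_W)\geq\dim(S\cap W)$. In case of equality, $\pi_W$ vanishes on the orthogonal complement of $S\cap W$ in $S$, and therefore preserves $S$.

Apply this to $W=uW_\sigma$ and integrate over $u$. We find that each term of the sum is at most $\frac12\dim S$. If all of them were equal to $\frac12\dim S$, then, by continuity, $S$ would be stable under all the operators $u\pi_\sigma u^{-1}$. By Zariski density, it would be stable under all $M(\C)$-conjugates of the $\mu_\sigma$. These cocharacters generate an algebraic subgroup which is defined over $\Q$ and contains the image of $\mu$, so this subgroup is $M_\C$. This contradicts the irreducibility of $V_\C$.
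\end{proof}

\subsection{A compactification}

\subsubsection{Regular functions}\label{sss.functions}
Fix a basis of $R$ over $E$. The coordinates of the images of its vectors under $\wedge^gx$ are homogeneous polynomials $c_j(x)$ of degree $g$, with coefficients in $E$. Consider all products $\prod_{\sigma\colon E\to\Qbar}\sigma(c_{j_\sigma})$. Their span over $\Qbar$ is stable under $\Gal(\Qbar/\Q)$, hence has a basis $(q_i)$ with rational coefficients. The quotients
\[ f_i(x)=q_i(x)^2/\det(x)^\nu \]
are regular functions on $\PGL_n$ without common zero.

By~\eqref{eq.H}, the ratio of $H_p^{2\nu}$ to $\max_i\abs{f_i}$ lies between two positive constants on $\PGL_n(\Q_p)$. For almost all $p$, the chosen basis of $R$ is orthonormal at all places above $p$, and the two generating families above are integral combinations of each other. The ratio is then equal to $1$.

\begin{lemm}\label{lemm.proper}
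Let $x\in\PGL_n(\C(\!(t)\!))$ be a point which does not belong to $\PGL_n(\C[\![t]\!])$. Then $\min_i\ord_tf_i(x)<0$.
\end{lemm}

\begin{proof}
Represent $x$ by a matrix $k_1\operatorname{diag}(t^{m_1},\dots,t^{m_n})k_2$, with $k_1,k_2\in\GL_n(\C[\![t]\!])$, $m_1\geq\dots\geq m_n=0$ and $m_1>0$. Let $S_j\subset V_\C$ be the inverse image under $k_2(0)$ of the span of the first $j$ basis vectors.

Let $W\subset V_\C$ be a $g$-plane, with Pl\"ucker vector $w$, and let $I$ be the set of indices $j$ such that $W\cap S_j\neq W\cap S_{j-1}$. The coordinate of index $I$ of $k_2(0)w$ is nonzero, since it is a triangular determinant in a basis of $W$ adapted to the flag. The same coordinate of $k_2w$ is therefore a unit. It follows that some coordinate of $(\wedge^gx)w$ has order at most
\[ \sum_{j\in I}m_j=\sum_{j=1}^{n-1}(m_j-m_{j+1})\dim(W\cap S_j). \]
On the other hand, $\ord_t\det x=\sum_{j=1}^{n-1}(m_j-m_{j+1})j$.

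Since $\mathscr F_\sigma$ is irreducible, it has a point $W_\sigma$ which minimizes all the dimensions $\dim(W\cap S_j)$ at once. We obtain
\[ \min_i\ord_tf_i(x)\leq\sum_{j=1}^{n-1}(m_j-m_{j+1})
 \Bigl(2\sum_\sigma\dim(W_\sigma\cap S_j)-\nu j\Bigr). \]
The right-hand side is negative by Lemma~\ref{lemm.stable}.
\end{proof}

\begin{prop}\label{prop.compactification}
Let $G\neq\{1\}$ be a connected semisimple subgroup of $\PGL_n$ over $\Q$. There exist a smooth projective compactification $X$ of $G$, whose boundary $\bigcup_{\alpha\in\mathscr D}D_\alpha$ has strict normal crossings over $\Qbar$, and rational numbers $\lambda_\alpha>0$, with the following property. Endow the line bundles $\mathscr O_X(D_\alpha)$ with metrics defined by a model, and let $\mathsf f_\alpha$ be their canonical sections. Then the function
\[ H_p(x)\prod_{\alpha\in\mathscr D}\norm{\mathsf f_\alpha(x)}_p^{\lambda_\alpha} \]
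lies between two positive constants on $G(\Q_p)$, and is equal to $1$ for almost all $p$.
\end{prop}

Here the $D_\alpha$ are the irreducible components of the boundary over $\Q$.

\begin{proof}
By resolution of singularities, we may choose $X$ so that the map with homogeneous coordinates $1$ and $(f_i)$ extends to a morphism from $X$ to a projective space. Let $L=\sum2\nu\lambda_\alpha D_\alpha$ be the pull-back of the hyperplane at infinity. Consider a complex arc transverse to $D_\alpha$ at a general point. Since $G$ is closed in $\PGL_n$, Lemma~\ref{lemm.proper} applies to this arc and shows that $\lambda_\alpha>0$.

The canonical section $\mathsf f_L$ thus vanishes on the whole boundary. Consequently, the sections $f_i\mathsf f_L$ have no common zero there, and they have none on $G$ either. They define an adelic metric on $\mathscr O_X(L)$ for which $\norm{\mathsf f_L}_p^{-1}=\max_i\abs{f_i}$. Two adelic metrics on a line bundle have a bounded ratio at each prime and agree at almost all primes. The proposition now follows from~\S\ref{sss.functions}.
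\end{proof}

\section{Height zeta functions and counting}\label{sec.zeta}

We work under the hypotheses of Theorem~\ref{theo.count}. Put $\mathsf K_p=G(\Q_p)\cap\PGL_n(\Z_p)$ and $\mathsf K=\prod_p\mathsf K_p$. Since $\End(A)=\Z$, the varieties $A_x$ and $A_y$ are isomorphic if and only if $\Lambda_x$ and $\Lambda_y$ are homothetic. The isomorphism classes to be counted are therefore in bijection with $\mathsf K\backslash G(\AF)$. By Theorem~\ref{theo.height}, in the domain of absolute convergence, one has
\[ Z(s):=\sum_{x\in\mathsf K\backslash G(\AF)}e^{-s(h(A_x)-h(A))}=\prod_pZ_p(s),
 \qquad Z_p(s)=\sum_{x\in\mathsf K_p\backslash G(\Q_p)}e^{-s\delta_p(x)}. \]

\subsection{Local integrals}

\subsubsection{The exponents}
Let $\omega$ be a nonzero invariant form of top degree on $G$, and write its divisor on $X$ as $-\sum d_\alpha D_\alpha$. We first study the series
\[ Z_p^0(s)=\sum_{x\in\mathsf K_p\backslash G(\Q_p)}H_p(x)^{-s}
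 =\frac1{\abs\omega_p(\mathsf K_p)}\int_{G(\Q_p)}H_p(x)^{-s}\,\abs\omega_p. \]
Put $s_\alpha=\lambda_\alpha s-d_\alpha+1$. By Proposition~\ref{prop.compactification}, the measure being integrated is, up to a bounded factor, $\prod_\alpha\norm{\mathsf f_\alpha}_p^{s_\alpha-1}$ times a smooth measure on the compact manifold $X(\Q_p)$. As the boundary has normal crossings, the integral converges absolutely when $\Re s_\alpha>0$ for all $\alpha$ \cite[\S4.1]{clt}.

At a prime where $G$ is split, the series has infinitely many terms and diverges for $s=0$. Hence some $d_\alpha$ is at least $1$. We define
\[ a=\max_{\alpha\in\mathscr D}\frac{d_\alpha}{\lambda_\alpha}>0,\qquad
 \mathscr B=\{\alpha\in\mathscr D\,;\,d_\alpha=a\lambda_\alpha\},\qquad b=\#\mathscr B. \]
For $\alpha\in\mathscr B$, one has $s_\alpha=1+\lambda_\alpha(s-a)$. Fix $\eta$, with $0<\eta<\min(\frac14,\frac a2)$, so small that in the strip
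\begin{equation}\label{eq.strip}
 a-2\eta\leq\Re s\leq a+1
\end{equation}
one has $\Re s_\alpha\geq\frac34$ for $\alpha\in\mathscr B$, and $\Re s_\alpha\geq1+\eta$ for $\alpha\notin\mathscr B$. Each $Z_p^0$ is holomorphic and bounded in this strip. By~\eqref{eq.delta}, so is each $Z_p$.

\subsubsection{Primes of good reduction}
Let $F_\alpha$ be the algebraic closure of $\Q$ in the function field of $D_\alpha$, and let $c_\alpha(p)$ be the number of its primes of degree $1$ above $p$.

\begin{lemm}\label{lemm.denef}
Uniformly in the strip~\eqref{eq.strip}, one has
\[ Z_p^0(s)=1+\sum_{\alpha\in\mathscr B}c_\alpha(p)\,p^{-s_\alpha}+\mathrm O(p^{-1-\eta}). \]
\end{lemm}

\begin{proof}
We may assume that $p$ is large. Let $(D_\beta)$ be the irreducible components of the boundary over $\Q_p$. Let $r_\beta$ be the number of geometric components of $D_\beta$, and put $s_\beta=s_\alpha$ if $D_\beta\subset D_\alpha$. For a set $B$ of indices, let $D_B^\circ$ be the locus of points which lie on $D_\beta$ exactly when $\beta\in B$. Since $\abs\omega_p(\mathsf K_p)=p^{-\dim G}\#G(\F_p)$, Denef's formula~\cite{denef}, in the form given in~\cite[\S4.1]{clt}, states that
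\[ Z_p^0(s)=\sum_B\frac{\#D_B^\circ(\F_p)}{\#G(\F_p)}
 \prod_{\beta\in B}\frac{p^{r_\beta}-1}{p^{r_\beta s_\beta}-1}. \]

The empty set contributes $1$. In general, put $j=\sum_{\beta\in B}r_\beta$. A rational point of $D_B^\circ$ lies on $j$ geometric components, so that $\#D_B^\circ(\F_p)\ll p^{\dim G-j}$. The term of index $B$ is therefore $\mathrm O(p^{-3j/4})$, which is acceptable if $j\geq2$.

If $j=1$, then $B$ consists of one geometrically irreducible component of some $D_\alpha$, and there are $c_\alpha(p)$ such components. By the Lang--Weil estimate, each of them contributes $p^{-s_\alpha}+\mathrm O(p^{-5/4})$. For $\alpha\notin\mathscr B$, this is $\mathrm O(p^{-1-\eta})$.
\end{proof}

\subsection{The Euler product}

The errors in~\eqref{eq.delta} are not summable over all primes. However, there is no error at the trivial coset, and the other cosets have total weight $\mathrm O(1/p)$ at $s=a$. This allows us to continue $Z$ beyond its abscissa of convergence. Let $\zeta_{F_\alpha,p}$ be the factor at $p$ of the Dedekind zeta function of $F_\alpha$, and put
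\[ \Phi_p(s)=Z_p(s)\prod_{\alpha\in\mathscr B}\zeta_{F_\alpha,p}(s_\alpha)^{-1}. \]

\begin{prop}\label{prop.euler}
The product $\Phi=\prod_p\Phi_p$ converges locally uniformly in the strip~\eqref{eq.strip}, and $\Phi(a)>0$. The series $Z(s)$ converges for $\Re s>a$, and
\begin{equation}\label{eq.factor}
 Z(s)=\Phi(s)\prod_{\alpha\in\mathscr B}\zeta_{F_\alpha}\bigl(1+\lambda_\alpha(s-a)\bigr).
\end{equation}
Moreover, there is a constant $\kappa$ such that this continuation satisfies $\abs{Z(s)}\ll\log^\kappa(3+\abs{\Im s})$ in the region
\[ a-\frac\eta{\log(3+\abs{\Im s})}\leq\Re s\leq a+1,\qquad\abs{\Im s}\geq1. \]
\end{prop}

\begin{proof}
If $y$ is real and $\abs y\leq C\log p/p$, one has, in the strip,
\[ \abs{e^{-sy}-1}\ll\min\bigl(1,\abs s\log p/p\bigr). \]
We apply this to $y=\delta_p(x)-\log H_p(x)$, which vanishes on the trivial coset, and obtain
\[ \abs{Z_p(s)-Z_p^0(s)}\ll\min\Bigl(1,\frac{\abs s\log p}p\Bigr)\bigl(Z_p^0(\Re s)-1\bigr). \]
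Let $\xi$ be the minimum of $1$ and of the numbers $\Re s_\alpha$; thus $\xi\geq\frac34$. By Lemma~\ref{lemm.denef}, the last factor is $\mathrm O(p^{-\xi})$. Since $\zeta_{F_\alpha,p}(s_\alpha)=1+c_\alpha(p)p^{-s_\alpha}+\mathrm O(p^{-3/2})$, the same lemma now gives
\begin{equation}\label{eq.Phi}
 \abs{\Phi_p(s)-1}\ll p^{-1-\eta}+p^{-\xi}\min\Bigl(1,\frac{\abs s\log p}p\Bigr).
\end{equation}
For bounded $s$, the right-hand side is summable over $p$, whence the convergence of $\Phi$. Each $\Phi_p(a)$ is positive, so $\Phi(a)>0$. For real $s>a$, all the series have positive terms; this proves the convergence of $Z(s)$ and formula~\eqref{eq.factor}.

Now let $s$ lie in the region of the statement, and put $\tau=3+\abs{\Im s}$. Then $1-\xi\ll1/\log\tau$. For $p\leq\tau^2$, the right-hand side of~\eqref{eq.Phi} is $\mathrm O(1/p)$. For $p>\tau^2$, one has $\abs s\ll p^{1/2}$, and it is $\mathrm O(p^{-1-\eta}+p^{-5/4}\log p)$. Hence
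\[ \sum_p\abs{\Phi_p(s)-1}\ll\log\log\tau, \]
and $\abs{\Phi(s)}$ is bounded by a power of $\log\tau$. The same bound holds for the Dedekind zeta functions in~\eqref{eq.factor}, by the convexity estimate~\cite{rademacher}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.count}]
By Proposition~\ref{prop.euler}, the only pole of $Z$ in the strip is at $s=a$, and its order is $b$. We apply Theorem~\ref{theo.tauber} to the family of real numbers $h(A_x)$, whose generating series is $e^{-sh(A)}Z(s)$. This gives the asymptotic formula. The leading coefficient of $P$ is
\begin{equation}\label{eq.constant}
 \frac{e^{-ah(A)}}{a\,(b-1)!}\,
 \prod_{\alpha\in\mathscr B}\frac{\zeta^*_{F_\alpha}(1)}{\lambda_\alpha}\,
 \prod_p\Bigl(Z_p(a)\prod_{\alpha\in\mathscr B}\zeta_{F_\alpha,p}(1)^{-1}\Bigr),
\end{equation}
where $\zeta^*_{F_\alpha}(1)$ denotes the residue at $1$. Finally, the variety $X$ and the numbers $\lambda_\alpha$ and $d_\alpha$ were constructed from $G$ and $R$ alone.
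\end{proof}

\begin{coro}\label{coro.local}
Let $S$ be a finite set of primes, and let $y_p\in\mathsf K_p\backslash G(\Q_p)$ for $p\in S$. Among the varieties $A_x$ counted by $N_G(T)$, the proportion of those for which $x_p=y_p$ for all $p\in S$ tends to
\[ \prod_{p\in S}\frac{e^{-a\delta_p(y_p)}}{Z_p(a)}. \]
\end{coro}

\begin{proof}
For $p\in S$, replace the factor $Z_p(s)$ by its single term $e^{-s\delta_p(y_p)}$. Proposition~\ref{prop.euler} remains valid, and the constant~\eqref{eq.constant} is multiplied by the stated product.
\end{proof}

\section{Examples}\label{sec.examples}

\subsection{Local heights for the symplectic group}

For $x\in\GL_n(\Q_p)$ with elementary divisors $p^{m_1},\dots,p^{m_n}$, where $m_1\geq\dots\geq m_n$, put
\[ H_p^+(x)=\frac{\norm{\wedge^gx}}{\abs{\det x}^{1/2}}
 =p^{(m_1+\dots+m_g-m_{g+1}-\dots-m_n)/2}. \]
Assume that $M$ is the group of similitudes of a symplectic form on $V$. Then $\End(A)=\Z$, $E=\Q$, and $\mathscr F$ is the variety of Lagrangian subspaces.

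\begin{lemm}\label{lemm.lagrangian}
If the symplectic form is perfect on $\Lambda\otimes\Z_p$, then $H_p=H_p^+$. For every $p$, the function $\log(H_p/H_p^+)$ is bounded.
\end{lemm}

\begin{proof}
In a symplectic space of dimension $2g$ over a field, every subspace $S$ of dimension $g$ has a Lagrangian complement. Indeed, write $S=S_0\oplus S_1$, where $S_0$ is the radical of $S$. The whole space is an orthogonal sum $(S_0\oplus S_0')\perp S_1\perp S_2$, where $S_0'$ is isotropic and dual to $S_0$, and $\dim S_2=\dim S_1$. The sum of $S_0'$ and of the graph of an anti-isometry $S_2\to S_1$ is then a Lagrangian complement.

Suppose that the form is perfect, and write $x=k_1\operatorname{diag}(p^{m_i})k_2$ with $k_1,k_2\in\GL_n(\Z_p)$. By the preceding remark over $\F_p$, and since the Lagrangian Grassmannian is smooth over $\Z_p$, there is a Lagrangian direct summand $W$ of $\Z_p^n$ such that $k_2W$ is complementary to the span of the first $g$ basis vectors. Let $w$ be a generator of $\bigwedge^gW$. The coordinate of $k_2w$ of index $\{g+1,\dots,n\}$ is a unit. Hence $\norm{(\wedge^gx)w}=\norm{\wedge^gx}$, which proves the first assertion.

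For an arbitrary $p$, replace $\Lambda\otimes\Z_p$ by a self-dual lattice. This changes all the norms by bounded factors.
\end{proof}

Part a) of Theorem~\ref{theo.generic} follows from this lemma and from Theorem~\ref{theo.height}, since $\sum_{p\mid d}\log p/p\ll\log\log3d$.

\subsection{Computation of the exponents}

\subsubsection{The Cartan decomposition}
Let $G$ be $\PGL_n$ or $\PGSp_n$, and let $p$ be large. The double cosets of $\mathsf K_p$ are indexed by the dominant cocharacters $\chi=\sum n_k\varpi_k$, where the $\varpi_k$ are the fundamental coweights and the $n_k$ are nonnegative integers. The double coset of $\chi$ consists of $p^{\langle2\rho,\chi\rangle}(1+\mathrm O(1/p))$ single cosets, where $2\rho$ is the sum of the positive roots~\cite{macdonald}.

Put $r_k=\langle2\rho,\varpi_k\rangle$, and define $l_k$ by $H_p^+(\varpi_k(p))=p^{l_k}$. For real $s$, Lemma~\ref{lemm.lagrangian} gives
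\begin{equation}\label{eq.cartan}
 Z_p^0(s)=1+\bigl(1+\mathrm O(1/p)\bigr)\sum_{(n_k)\neq0}p^{-\sum_kn_k(sl_k-r_k)}.
\end{equation}
The product of these factors over the large primes thus has the same abscissa of convergence as $\prod_k\zeta(sl_k-r_k)$, and the same order of growth at this abscissa. Comparing with Lemma~\ref{lemm.denef}, we see that
\[ a=\max_k\frac{r_k+1}{l_k}, \]
and that $b$ is the number of indices at which this maximum is attained.

\subsubsection{The full isogeny class}
For $G=\PGL_n$ and $1\leq k\leq n-1$, one has $r_k=k(n-k)$ and $l_k=\frac12\min(k,n-k)$. The ratio $(r_k+1)/l_k$ is unchanged under $k\mapsto n-k$. For $k\leq g$, it equals $2(n-k)+2/k$, which is strictly decreasing in $k$. Hence $a=4g$, and the maximum is attained exactly for $k=1$ and $k=n-1$. These indices correspond to quotients by subgroups of order $p$ and of index $p$ in $A[p]$. They coincide only when $g=1$.

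We conclude that $b=1$ for $g=1$ and $b=2$ for $g\geq2$, which proves part b) of Theorem~\ref{theo.generic}. In view of~\eqref{eq.cartan}, we may compare $Z(s)$ with $\zeta(1+(s-4g)/2)^b$, and the constant is
\begin{equation}\label{eq.c}
 c=\frac{2^b}{4g}\,e^{-4g\,h(A)}\prod_p\Bigl(1-\frac1p\Bigr)^bZ_p(4g).
\end{equation}

\subsubsection{Principal polarizations}
Let $A$ be principally polarized, with $g\geq2$. Since $\End(A)=\Z$, the Riemann form of any polarization of $A_x$ is a rational multiple of that of $A$. Thus $A_x$ has at most one principal polarization. It has one if and only if $\Lambda_x$ is self-dual up to a scalar, that is, if and only if the class of $x$ has a representative in $\PGSp_n(\AF)$.

For $G=\PGSp_n$ and $k<g$, one has $r_k=k(2g-k+1)$ and $l_k=k$. The ratio $(r_k+1)/l_k=2g+1-k+1/k$ is largest for $k=1$ only, where it equals $2g+1$. For $k=g$, one has $r_g=g(g+1)/2$ and $l_g=g/2$, and the ratio is $g+1+2/g<2g+1$. Hence $a=2g+1$ and $b=1$. This completes the proof of Theorem~\ref{theo.generic}.

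\subsection{Elliptic curves}

Let $A$ be an elliptic curve without complex multiplication, with a model over a number field whose Galois group acts transitively on the cyclic subgroups of order $p^m$, for all $p$ and $m$. The corresponding quotients all have the same height. Autissier's formula for their mean height~\cite{aut1} then gives the exact value
\[ \delta_p=\Bigl(\frac m2-\varepsilon_{p,m}\Bigr)\log p,\qquad
 \varepsilon_{p,m}=\frac{p^m-1}{p^{m-1}(p^2-1)}, \]
on these $(p+1)p^{m-1}$ cosets. By~\eqref{eq.c},
\[ N(T)\sim\frac12\,e^{4(T-h(A))}\prod_p\Bigl(1-\frac1p\Bigr)
 \Bigl(1+\Bigl(1+\frac1p\Bigr)\sum_{m\geq1}p^{-m+4\varepsilon_{p,m}}\Bigr). \]

\subsection{Other Mumford--Tate groups}

Let $A$ be any abelian variety of dimension $g\geq2$ with $\End(A)=\Z$. Lemma~\ref{lemm.HT} does not use the Mumford--Tate conjecture. It shows that $\delta_p\leq\delta_p^+$, where $\delta_p^+$ vanishes on the trivial coset and equals $\log H_p^++2g\log p/(p-1)$ elsewhere.

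By Lemma~\ref{lemm.lagrangian}, the $H_p^+$ are the local heights attached to a unimodular symplectic form. The analysis of Section~\ref{sec.zeta} uses no property of the functions $\delta_p$ other than~\eqref{eq.delta}, so it applies to the $\delta_p^+$. We deduce the unconditional lower bound
\[ N(T)\gg Te^{4gT}\qquad(T\to\infty). \]
In particular, $a\geq4g$ in Theorem~\ref{theo.count} when $G=\PGL_n$. We do not know whether a Mumford--Tate group smaller than $\GSp_{2g}$ can give a larger exponent.

\appendix

\section{A Tauberian theorem}

The following statement is proved by the classical argument for the prime number theorem with error term.

\begin{atheo}\label{theo.tauber}
Let $(h_i)$ be a family of real numbers such that $D(s)=\sum e^{-sh_i}$ converges absolutely for $\Re s>a$, and let $0<\eta<a$. Assume that $D$ extends meromorphically to a neighborhood of the region
\[ a-\eta/\log(3+\abs{\Im s})\leq\Re s\leq a+1, \]
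with a single pole, at $s=a$, of order $b\geq1$. Assume also that $\abs{D(s)}\ll\log^\kappa(3+\abs{\Im s})$ in this region when $\abs{\Im s}\geq1$. Then there exist $\varepsilon>0$ and a polynomial $P$ of degree $b-1$ such that
\[ \#\{i\,;\,h_i\leq T\}=P(T)e^{aT}+\mathrm O\bigl(e^{aT-\varepsilon\sqrt T}\bigr). \]
The leading coefficient of $P$ is $\lim_{s\to a}(s-a)^bD(s)\big/\bigl(a\,(b-1)!\bigr)$.
\end{atheo}

\begin{proof}
Let $\mathscr N(T)$ be the counting function, and put
\[ \mathscr N_1(T)=\int_{-\infty}^T\mathscr N(u)\dd u=\sum_i\max(T-h_i,0)
 =\frac1{2\pi\mathrm i}\int_{\Re s=a+1}D(s)e^{sT}\,\frac{\mathrm ds}{s^2}. \]
We move the contour to the left boundary of the region. The residue at $s=a$ has the form $P_1(T)e^{aT}$, where $P_1$ has degree $b-1$ and leading coefficient $\lim_{s\to a}(s-a)^bD(s)/(a^2(b-1)!)$. The remaining integral is
\[ \ll e^{aT}\int_0^\infty e^{-\eta T/\log(3+u)}\,\frac{\log^\kappa(3+u)}{1+u^2}\dd u. \]
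Splitting it at $u=e^{\sqrt T}$, we see that it is $\mathrm O(e^{aT-4\varepsilon\sqrt T})$ for some $\varepsilon>0$.

Put $y=e^{-2\varepsilon\sqrt T}$. Since $\mathscr N$ is nondecreasing,
\[ \frac{\mathscr N_1(T)-\mathscr N_1(T-y)}y\leq\mathscr N(T)
 \leq\frac{\mathscr N_1(T+y)-\mathscr N_1(T)}y. \]
Both quotients are equal to
\[ \bigl(aP_1(T)+P_1'(T)\bigr)e^{aT}+\mathrm O\bigl(T^{b-1}e^{aT-2\varepsilon\sqrt T}\bigr). \]
The theorem follows, with $P=aP_1+P_1'$.
\end{proof}

\end{document}
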